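\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in,a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand\AA{\mathbb{A}}
\newcommand\CC{\mathbb{C}}
\newcommand\FF{\mathbb{F}}
\newcommand\HH{\mathbb{H}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\cS{\mathcal{S}}
\newcommand\bfe{\mathbf{e}}
\newcommand\rH{\mathrm{H}}
\newcommand\rO{\mathrm{O}}
\newcommand\SO{\mathrm{SO}}
\newcommand\SL{\mathrm{SL}}
\newcommand\GL{\mathrm{GL}}
\newcommand\Sp{\mathrm{Sp}}
\newcommand\Mp{\mathrm{Mp}}
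\newcommand\Sym{\mathrm{Sym}}
\newcommand\cusp{\mathrm{cusp}}
\newcommand\tm{\widetilde{m}}
\DeclareMathOperator\tr{tr}

\title[Cuspidal cohomology of hyperbolic manifolds]{The degrees of the cuspidal cohomology of congruence hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the degrees in which a non-compact congruence hyperbolic $n$-manifold can have cuspidal cohomology. For $0<j<n$, this happens in degree $j$ if and only if $\frac n3-1\le j\le \frac{2n}3+1$. Below this range the cohomology injects into that of the cusps, at every level. In particular, for $n\ge 7$ the first rational homology is generated by parabolic elements.

The same answer holds in each commensurability class, except that degrees $2$ and $7$ do not occur for $\SO(9,1;\ZZ)$. The proof turns cuspidality into a basis problem for the theta series of the definite quadratic space at a cusp. In genus $j$ these theta series detect all cusp forms of the relevant weight once the rank is at least $3j+3$. In rank $3j+2$ we construct cusp forms of Ikeda type that are orthogonal to all of them.
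\end{abstract}

\maketitle

\section{Introduction}

\subsection{Cuspidal cohomology of hyperbolic manifolds}
Since the work of Millson \cite{Mi}, congruence hyperbolic manifolds have been known to carry a great deal of cohomology. It can be constructed from totally geodesic cycles or from theta series \cite{Li}. When such a manifold $M$ is not compact, the \emph{cuspidal cohomology} $\rH^j_\cusp(M)$ is the space of harmonic $j$-forms whose constant terms vanish at all cusps. Topologically, it is the kernel of the restriction of $\rH^j(M,\CC)$ to the cusps. A basic problem is to decide in which degrees it can be non-zero.

Non-vanishing around the middle degree is obtained from the trace formula and Lefschetz numbers \cite{RS,BLS}. In the other direction, Li--Schwermer \cite{LS} proved a vanishing theorem for classical groups, using that cusp forms are non-singular in the sense of Howe. This condition does not distinguish between the infinite-dimensional representations of $\SO(n,1)$, and we know of no earlier vanishing theorem for hyperbolic manifolds that holds at all levels. Bergeron--Millson--M{\oe}glin \cite{BMM} showed that for $j<n/3$ the space $\rH^j_\cusp(M)$ is spanned by the projections of totally geodesic cycles, which does not decide whether it is zero. Our main result solves the problem.

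\begin{theorem}\label{thm:main}
Let $0<j<n$. There is a non-compact congruence hyperbolic $n$-manifold $M$ with $\rH^j_\cusp(M)\neq0$ if and only if
\[
\frac n3-1\ \le\ j\ \le\ \frac{2n}{3}+1 .
\]
\end{theorem}

\subsection{The range in a fixed commensurability class}
Let $V$ be an isotropic quadratic space over $\QQ$ of signature $(n,1)$, with $n\ge2$. A \emph{congruence manifold attached to $V$} is a quotient $M=\Gamma\backslash\HH^n$, where
\[
\Gamma=\SO(V)(\QQ)\cap\bigl(\SO_0(n,1)\times K\bigr)
\]
is torsion free and $K\subset \SO(V)(\AA_f)$ is a compact open subgroup. These are the manifolds meant in Theorem \ref{thm:main}. Every non-compact arithmetic hyperbolic manifold is commensurable with one of them. The Hodge star exchanges $\rH^j_\cusp$ and $\rH^{n-j}_\cusp$, so we may assume $j\le n/2$.

\begin{theorem}\label{thm:general}
Let $V$ be as above and $1\le j\le n/2$. Call $(V,j)$ \emph{exceptional} if $j=2$ and $V$ is the space of the form $x_1^2+\dots+x_9^2-x_0^2$.
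\begin{enumerate}[(i)]
\item If $n>3j+3$, or if $(V,j)$ is exceptional, then $\rH^j_\cusp(M)=0$ for every congruence manifold $M$ attached to $V$.
\item In all other cases, $\rH^j_\cusp(M)\ne0$ for some congruence manifold $M$ attached to $V$.
\end{enumerate}
\end{theorem}

Theorem \ref{thm:main} follows at once.

\begin{remark}[Use of Arthur's classification]
We quote two published theorems that rest on the endoscopic classification \cite{Ar} and inherit its hypotheses. They are stated as Theorems \ref{thm:BMM} and \ref{thm:NR}. The first is used in (i), and the second in (ii) when $n<3j+3$. Sections \ref{sec:basis} and \ref{sec:lift}, and the extreme case $n=3j+3$ of (ii), do not use them.
\end{remark}

\subsection{Topology seen from the cusps}
The vanishing statement has the following consequences.

\begin{corollary}\label{cor:top}
Let $M=\Gamma\backslash\HH^n$ be a non-compact congruence manifold with $h$ cusps.
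\begin{enumerate}[(a)]
\item If $n>3j+3$, then $\rH_j(M,\QQ)$ is spanned by cycles lying in the cusps, and $b_j(M)\le\binom{n-1}{j}h$.
\item If $n\ge7$, then the quotient of $\Gamma$ by the subgroup generated by its unipotent elements has finite abelianization, and every closed connected two-sided hypersurface of $M$ separates.
\end{enumerate}
\end{corollary}

\subsection{The proof strategy}
Write $V=V_0\oplus H$, where $H$ is a hyperbolic plane and $V_0$ is positive definite of dimension $n-1$. The argument has three parts.
\begin{enumerate}[leftmargin=*]
\item (Obstruction at the cusps) By \cite{BMM}, cuspidal classes of degree $j<n/3$ are theta lifts of Siegel cusp forms of genus $j$ and weight $\frac{n+1}{2}$. By Rallis' tower property, such a lift is cuspidal exactly when the Siegel form is orthogonal to the theta series of $V_0$. A reduction of the same kind, to a basis problem for the lattices at the boundary, is used for Picard groups of Baily--Borel compactifications in \cite{BF,HLMY}.
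\item (Basis problem) If $\dim V_0\ge 3j+3$, no cusp form is orthogonal to these theta series (Theorem \ref{thm:basis}). We use the integral of Andrianov--Kalinin \cite{AK} and Piatetski-Shapiro--Rallis \cite{PSR}. It converges absolutely in this range, whereas the doubling integral used in \cite{Boe,Li} needs dimension about $4j$.
\item (Sharpness) For $\dim V_0=3j+2$ we construct cusp forms whose Fourier coefficients are supported on a single class of quadratic forms over some $\QQ_p$ (Theorem \ref{thm:lift}). The method is that of Ikeda--Yamana \cite{Ik,IY}, who exclude supercuspidal components. Here the supercuspidal component at $p$ is what produces the orthogonality.
\end{enumerate}

\subsection{Organization of the paper}
Section \ref{sec:prelim} recalls the Weil representation and the facts on theta lifts that we need. Sections \ref{sec:basis} and \ref{sec:lift} treat the two sides of the basis problem and involve only Siegel modular forms. Section \ref{sec:coh} relates theta lifts to cohomology. The results above are proved in Section \ref{sec:proof}.

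\subsection*{Notations and conventions}
\begin{itemize}[leftmargin=2em]
\item We put $\bfe(x)=e^{2\pi ix}$, and $\psi$ is the character of $\QQ\backslash\AA$ with $\psi_\infty=\bfe$. For a $\QQ$-group $G$ we write $[G]=G(\QQ)\backslash G(\AA)$.
\item Quadratic spaces are non-degenerate. For a tuple $x$ of vectors, $Q(x)=\frac12((x_a,x_b))$. We write $T[a]={}^taTa$, and $\langle u\rangle$ is the line with quadratic form $uy^2$.
\item $\mathbf D_q$ is the anisotropic space of dimension $4$ over $\QQ_q$. Brackets around a quadratic space denote its Witt class.
\end{itemize}

\section{Siegel modular forms and theta lifts}\label{sec:prelim}

\subsection{Weil representation}
Let $G=\Sp_{2j}$. Its Siegel parabolic $P$ consists of the usual elements $n(b)m(a)$, with $b\in\Sym_j$ and $a\in\GL_j$. We view $G(\QQ)$ and the unipotent subgroups inside the metaplectic cover $\Mp_{2j}(\AA)$, and $\tm$ denotes a lift of $m(a)$. For a quadratic space $E$, the Weil representation $\omega_E$ on the Schwartz space of $E^j$ satisfies, locally and globally,
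\[
\omega_E(n(b))\varphi(x)=\psi(\tr bQ(x))\varphi(x),\qquad
\omega_E(\tm)\varphi(x)=\chi_E(\tm)|\det a|^{\frac{\dim E}{2}}\varphi(xa).
\]
The unitary character $\chi_E$ depends only on the dimension and determinant of $E$. We have $\omega_{E\oplus E'}=\omega_E\otimes\omega_{E'}$ and $\overline{\omega}_E=\omega_{E(-1)}$.

For a prime $q$ and $z\in\CC$, let $I_q(E,z)$ be the space of smooth functions on $\Mp_{2j}(\QQ_q)$ with
\[
\Phi(n(b)\tm g)=\chi_E(\tm)|\det a|^{\frac{\dim E}{2}+z}\,\Phi(g).
\]
Sending $\varphi$ to $g\mapsto\omega_E(g)\varphi(0)$ gives an equivariant map $\cS(E_q^j)\to I_q(E,0)$.

\subsection{Siegel modular forms}
For $g\in\Mp_{2j}(\RR)$, let $J(g,Z)$ be the corresponding square root of $\det(CZ+D)$. A \emph{cusp form of genus $j$ and weight $k\in\frac12\ZZ$} is an automorphic form on $G(\QQ)\backslash\Mp_{2j}(\AA)$ of the shape
\[
f(g_\infty g_f)=J(g_\infty,i)^{-2k}\sum_{T>0}a(T,g_f)\,\bfe\bigl(\tr T g_\infty(i)\bigr).
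\]
No level is fixed. We write $f_T$ for the $T$-th term.

Let $\Pi$ be a smooth representation of $\Mp_{2j}(\AA_f)$. Equivariant maps from $\Pi$ to cusp forms of weight $k$ correspond to convergent series $F(Z;\Phi)=\sum_{T>0}a_T(\Phi)\bfe(\tr TZ)$, linear in $\Phi\in\Pi$, such that
\begin{equation}\label{eq:law}
F(\gamma Z;\gamma_f\Phi)=J(\gamma_\infty,Z)^{2k}F(Z;\Phi)\qquad\text{for }\gamma=\gamma_\infty\gamma_f\in G(\QQ).
\end{equation}

\subsection{Theta lifts}
For $\varphi\in\cS(E(\AA)^j)$, $h\in\rO(E)(\AA)$ and a cuspidal automorphic form $f$, put
\[
\theta_E(g,h;\varphi)=\sum_{x\in E^j}\omega_E(g)\varphi(h^{-1}x),\qquad
\theta_E(f,\varphi)(h)=\int_{[G]}\theta_E(g,h;\varphi)\overline{f(g)}\,dg .
\]
For a cuspidal representation $\sigma$, let $\Theta_E(\sigma)$ be the span of the $\theta_E(f,\varphi)$ with $f\in\sigma$. We use the following facts.
\begin{enumerate}[label=(F\arabic*),leftmargin=*]
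\item\label{F:tower} (Tower property \cite{Ra}) If $V=V_0\oplus H$ with $V_0$ anisotropic, then $\Theta_V(\sigma)$ consists of cusp forms if and only if $\Theta_{V_0}(\sigma)=0$.
\item\label{F:SW} (Siegel--Weil formula \cite{We}) If $\dim W>2j+2$ and $[\rO(W)]$ has volume one, then
\[
\int_{[\rO(W)]}\theta_W(g,h;\varphi)\,dh=\sum_{\gamma\in P(\QQ)\backslash G(\QQ)}\omega_W(\gamma g)\varphi(0).
\]
Both sides converge absolutely, with majorants of moderate growth.
\item\label{F:onto} (\cite{KR92}, \cite[\S7]{GI}) The map $\cS(W_q^j)\to I_q(W,0)$ is onto if $\dim W>2j+2$. It is also onto if $\dim W=2j+2$ and $[W_q]\ne[\mathbf D_q]$.
\item\label{F:cons} (Conservation relation for the trivial representation \cite{SZ}) If $[E_q]=[\mathbf D_q]$ and $\dim E_q<4j+4$, then $\cS(E_q^j)$ has no non-zero $G(\QQ_q)$-invariant functional.
\end{enumerate}

\section{Cusp forms detected by theta series}\label{sec:basis}

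\subsection{The basis problem in dimension at least $3j+3$}

\begin{theorem}\label{thm:basis}
Let $E$ have signature $(d,\epsilon)$ with $\epsilon\in\{0,1\}$ and $\dim E\ge3j+3$. Let $f\neq0$ be a cusp form of genus $j$ and weight $k=\frac{d-\epsilon}{2}+1$. Then $\theta_E(f,\varphi)\ne0$ for some $\varphi$.
\end{theorem}

\begin{proof}
After translating $f$ by $\Mp_{2j}(\AA_f)$, we may assume $f_T(1)\ne0$ for some $T>0$. Since $\dim E\ge j+3$ and $d\ge j$, the Hasse--Minkowski theorem gives $x_0\in E^j$ with $Q(x_0)=T$. Let $U$ be the span of $x_0$ and $W=U^\perp$. Then $\dim W>2j+2$.

\medskip\noindent\textbf{Step 1: Unfolding.}
For $\phi\in\cS(U(\AA_f)^j)$ put
\[
\varphi_U(x)=\phi(x_f)\,\det(x_\infty)\,e^{-2\pi\tr Q(x_\infty)},
\]
with the determinant taken in the basis $x_0$. Then $\vartheta(g)=\theta_U(g,1;\varphi_U)$ is a cusp form of weight $\frac j2+1$.

Take $\varphi_W$ equal to the Gaussian at infinity, which has weight $k-\frac j2-1$, and set $\Phi(g)=\omega_W(g)\varphi_W(0)$. Let $K'\subset\Mp_{2j}(\AA_f)$ be a sufficiently small compact open subgroup fixing $f$ and $\phi$. By \ref{F:onto} we can arrange that the finite part of $\Phi$ is right $K'$-invariant, is supported over $P(\AA_f)K'$, and has value $1$ at the identity. By \ref{F:SW},
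\begin{equation}\label{eq:period}
\int_{[\rO(W)]}\theta_E(f,\varphi_U\otimes\varphi_W)(h)\,dh=\int_{P(\QQ)\backslash G(\AA)}\Phi(g)\vartheta(g)\overline{f(g)}\,dg .
\end{equation}
The integrand on the right is invariant under $K'$. It is also invariant under the maximal compact subgroup at infinity, because the weights cancel. So the integral is a positive multiple of the integral over $P(\QQ)\backslash P(\AA)$.

Now integrate over the unipotent radical. As $f$ is cuspidal, only the bases $x$ of $U$ contribute, and $\GL_j(\QQ)$ permutes them simply transitively. Hence \eqref{eq:period} is a positive multiple of
\begin{equation}\label{eq:D}
D(\phi)=\int_{\GL_j(\AA)}\chi_E(\tm)\overline{f_T(\tm)}\,\varphi_U(x_0a)\,|\det a|^{\frac{\dim E}{2}-j-1}\,d^\times a,
\end{equation}
provided this integral converges absolutely.

\medskip\noindent\textbf{Step 2: Absolute convergence.}
Choose $N\ge3$ such that $a\mapsto\chi_E(\tm)\overline{f_T(\tm)}$ is right invariant under $K_N=\{a\in\GL_j(\widehat\ZZ):a\equiv1\bmod N\}$. Let $\phi_0$ be the characteristic function of $x_0(1+N\mathrm M_j(\widehat\ZZ))$, and form $\vartheta$ from $\phi_0$.

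Suppose that two bases $x,x'$ of $U$ satisfy $Q(x)=Q(x')$, and that $\varphi_U(xa)$ and $\varphi_U(x'a)$ are both non-zero. Then $x'=\gamma x$ with $\gamma\in\rO(U)(\QQ)$ and $\det\gamma\equiv1\bmod N$. So $\det\gamma=1$ and $\varphi_U(xa)=\varphi_U(x'a)$. Thus there is no cancellation inside any Fourier coefficient $\vartheta_{T'}(\tm)$, and the integral of the absolute value in \eqref{eq:D} equals
\[
\int_{[\GL_j]}\ \sum_{T'>0}|\vartheta_{T'}(\tm)|\,|f_{T'}(\tm)|\ |\det a|^{\frac{\dim W}{2}-j-1}\,d^\times a .
\]
By Parseval's identity, the inner sum is at most $\int_{[\Sym_j]}(|\vartheta|^2+|f|^2)(n(b)\tm)\,db$. Folding back, the integral is bounded by a constant times
\[
\int_{[G]}\bigl(|\vartheta(g)|^2+|f(g)|^2\bigr)\sum_{\gamma\in P(\QQ)\backslash G(\QQ)}|\Phi(\gamma g)|\,dg .
\]
This is finite by \ref{F:SW}, since $\vartheta$ and $f$ are cusp forms. Therefore $D(\phi)$ converges absolutely whenever $|\phi|\le\phi_0$.

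\medskip\noindent\textbf{Step 3: Isolating one coefficient.}
For $X>0$ let $\phi_X$ be the restriction of $\phi_0$ to those $x$ for which $\det x$ is a unit at all primes $q\le X$. As $X\to\infty$, the function $a\mapsto\phi_X(x_0a)$ on $\GL_j(\AA_f)$ tends pointwise to the characteristic function of $K_N$. The archimedean integrand in \eqref{eq:D} is right $\rO(j)$-invariant, so it can be computed on $\det a>0$. Dominated convergence gives
\[
\lim_{X\to\infty}D(\phi_X)=\operatorname{vol}(K_N)\,\overline{a(T,1)}\int_{\GL_j(\RR)}|\det a|^{k+\frac{\dim E}{2}-j}e^{-4\pi\tr T[a]}\,d^\times a\ne0 .
\]
So \eqref{eq:period} is non-zero for $\phi=\phi_X$ with $X$ large.
\end{proof}

\subsection{The case of $E_8$ in genus two}
We also need one case of dimension $3j+2$.

\begin{proposition}\label{prop:E8}
Let $E=E_8\otimes\QQ$, and let $\sigma$ be an irreducible cuspidal representation of $\Sp_4(\AA)$ containing a non-zero cusp form of weight $5$. Then $\Theta_E(\sigma)\ne0$.
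\end{proposition}

\begin{proof}
Keep the notation of the previous proof, with $f\in\sigma$ a pure tensor and $\phi=\phi_0$. Take $N$ divisible by $2$ and by all primes at which $f$ is not spherical or $T$ is not unimodular. Now $\dim W=6$. Every $E_q$ is split, so $[W_q]=-[U_q]\ne[\mathbf D_q]$, and \ref{F:onto} still provides $\Phi$.

Extend $\Phi$ to a flat section with parameter $z$. Since $W$ is anisotropic, its Eisenstein series $\mathbf E(g,z)$ is holomorphic at $z=0$, with value a non-zero multiple of the theta integral \cite{KR88}. It therefore suffices to show that $\int_{[G]}\mathbf E(g,z)\vartheta(g)\overline{f(g)}\,dg$ does not vanish at $z=0$.

For $\operatorname{Re}z>0$ this integral unfolds to \eqref{eq:D} with an extra factor $|\det a|^z$. By the unramified computation of \cite{AK,PSR}, it equals
\[
C(z)\,\frac{L^N(z+2,\sigma,\mathrm{std})}{L^N(z+3,\chi_W)\,\zeta^N(2z+4)} .
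\]
Here $C(z)$ is a non-zero constant times the archimedean integral, so $C(0)\ne0$. By \cite{Ws}, $\sigma$ is either tempered at almost all primes or of Saito--Kurokawa type. Enlarging $N$, we may thus assume that its Satake parameters at $q\nmid N$ have absolute value at most $q^{1/2}$. All three Euler products then converge absolutely at $z=0$, and the value is non-zero.
\end{proof}

\section{Cusp forms orthogonal to theta series}\label{sec:lift}

In this section $U$ is a positive definite space of dimension $j$ over $\QQ$, $p$ is a prime, and $\kappa\ge2$ is an integer. We prove the following.

\begin{theorem}\label{thm:lift}
There is a representation $\Pi=\bigotimes_q'\Pi_q$ of $\Mp_{2j}(\AA_f)$ with $\Pi_p=\omega_{U_p}$, together with a non-zero equivariant map from $\Pi$ to the cusp forms of genus $j$ and weight $\frac j2+\kappa$.
\end{theorem}

Fix an orthogonal basis $e$ of $U$, and write $Q(e)=\operatorname{diag}(u_1,\dots,u_j)$ and $u=u_1\cdots u_j$. Fix a finite set $\Sigma$ of primes that contains $2$, $p$ and all primes at which some $u_a$ is not a unit, and that satisfies $|\Sigma|\equiv\kappa\bmod 2$.

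\subsection{A cusp form of genus one}
The odd functions in $\omega_{\langle u\rangle}$ form an irreducible supercuspidal representation $\omega_q^-$ of $\Mp_2(\QQ_q)$.

\begin{lemma}\label{lem:seed}
There are a prime $\ell\notin\Sigma$ and an irreducible cuspidal representation $\tau$ of $\Mp_2(\AA)$ such that:
\begin{itemize}
\item $\tau_\infty$ is holomorphic of lowest weight $\kappa+\frac12$;
\item $\tau_q=\omega_q^-$ for $q\in\Sigma$;
\item for $q\notin\Sigma$, $\tau_q$ is a quotient of some $I_q(\langle u\rangle,z_q)$. If moreover $q\ne\ell$, then $\tau_q$ is spherical and $\operatorname{Re}z_q\ge\frac12$.
\end{itemize}
\end{lemma}

\begin{proof}
Define a genuine function $\xi=\prod_v\xi_v$ with $\xi_v(1)=1$ as follows. At infinity take the matrix coefficient of the lowest weight vector, which is integrable since $\kappa+\frac12>2$. For $q\in\Sigma$ take a matrix coefficient of $\omega_q^-$. For $q\notin\Sigma$ let $\xi_q$ be supported over $\SL_2(\ZZ_q)$. On $\SL_2(\ZZ_q)$ it is $1$ if $q\neq\ell$, while $\xi_\ell(g)$ is the proportion of points of $\mathbb P^1(\FF_\ell)$ fixed by $g$.

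The Poincar\'e series $\sum_{\gamma\in\SL_2(\QQ)}\xi(\gamma g)$ converges absolutely to a cusp form. Comparing central characters with those of the even Weil representations gives $\xi(-1)=(-1)^{\kappa+|\Sigma|}=1$. For fixed $\gamma\ne\pm1$ we have $\xi_\ell(\gamma)\le 2/(\ell+1)$ when $\ell$ is large. At $g=1$ the series is dominated by the one in which $\xi_\ell$ is replaced by the spherical function, and that series does not depend on $\ell$. So the value at $g=1$ tends to $2$ as $\ell\to\infty$.

Fix a large $\ell$, and let $\tau$ be an irreducible constituent of the representation generated by this non-zero form. It has the required components at $\infty$ and in $\Sigma$. At every other prime it has an Iwahori-fixed vector, so it is a quotient of an unramified principal series. For $q\ne\ell$ it is spherical and we take the standard module, noting that the unitary axis is $\operatorname{Re}z=\frac12$.
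\end{proof}

\subsection{Fourier functionals}
Let $E$ be either $U$ or a line $\langle u'\rangle$ with $u'\in\QQ_{>0}$. Put $r=\dim E$, and let $u_E$ be $u$ or $u'$ accordingly. We work in genus $r$, and determinants of elements of $E^r$ are taken in the given basis. Define a representation of $\Mp_{2r}(\AA_f)$ by
\[
\Pi(E)=\bigotimes_{q\in\Sigma}\cS(E_q^r)\ \otimes\ \sideset{}{'}\bigotimes_{q\notin\Sigma}I_q(E,z_q).
\]
For $T\in\Sym_r(\QQ)$ positive definite, we define a functional $w_T=\bigotimes_q w_{T,q}$ on $\Pi(E)$. It transforms under $n(b)$ by $\psi(\tr Tb)$.

For $q\in\Sigma$, fix a character $\nu_q$ of $\QQ_q^\times$ with $\nu_q(-1)=-1$. If some $x\in E_q^r$ has $Q(x)=T$, put
\[
w_{T,q}(\varphi)=\int_{\rO(E_q)}\nu_q(\det (hx))\,\varphi(hx)\,dh .
\]
The orbit of $x$ is closed, so this is a well-defined non-zero functional. For $r=1$ we use the counting measure. If there is no such $x$, put $w_{T,q}=0$.

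For $q\notin\Sigma$, let $\mathsf w\in\Sp_{2r}(\ZZ_q)$ be the Weyl element opposite to $P$, and consider the Jacquet integral
\[
W_{T,q}(\Phi)=\int_{\Sym_r(\QQ_q)}\Phi(\mathsf w\,n(b))\,\psi(-\tr Tb)\,db .
\]
It converges for $\operatorname{Re}z$ large, and on flat sections it is a Laurent polynomial in $q^{-z}$. For every $z$ it spans the one-dimensional space of functionals on $I_q(E,z)$ with this equivariance \cite{Ka,IY}.

Let $\varepsilon_q(T)\in\{0,\pm1\}$ be the Kronecker symbol at $q$ of $\QQ(\sqrt{\det T/u_E})$. If $E$ and $T$ are unimodular at $q$, Siegel's formula for local densities shows that the normalized spherical vector has
\[
W_{T,q}(\Phi_q^0)=b_q\,\bigl(1+\varepsilon_q(T)q^{-z_q}\bigr).
\]
Here $b_q$ does not depend on $T$. It equals $1$ if $r=1$, and in general it is a product of factors $1\pm q^{-\alpha z_q-\beta}$ with $\alpha,\beta>0$. For $q\notin\Sigma\cup\{\ell\}$ and any $T$, the right side is non-zero, and we let $w_{T,q}$ be $W_{T,q}$ divided by it. We put $w_{T,\ell}=W_{T,\ell}$.

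\begin{lemma}\label{lem:levi}
For $y\in\QQ^\times$ set $\eta(y)=\prod_{q\in\Sigma}\nu_q(y)^{-1}\prod_{q\notin\Sigma}|y|_q^{1-z_q}$. For $\gamma=m(a)$ with $a\in\GL_r(\QQ)$,
\[
w_T(\gamma_f\Phi)=J(\gamma_\infty,Z)^{r}\,\eta(\det a)\,w_{T[a]}(\Phi).
\]
\end{lemma}

\begin{proof}
Locally, $w_{T,q}\circ\tm$ is $\chi_E(\tm)|\det a|_q^{r/2}\,w_{T[a],q}$ times the $q$-factor of $\eta(\det a)$. For $q\in\Sigma$ this is immediate. For $q\notin\Sigma$, substitute $ab\,{}^ta$ for $b$, which has Jacobian $|\det a|_q^{r+1}$, and use $\chi_E(\mathsf w\tm\mathsf w^{-1})=\chi_E(\tm)$ and $\varepsilon_q(T[a])=\varepsilon_q(T)$. Finally, $\chi_E(\gamma_f)|\det a|_f^{r/2}=J(\gamma_\infty,Z)^r$ by the product formula.
\end{proof}

Suppose now $j\ge2$, and embed $\Mp_2$ in $\Mp_{2j}$ through the last coordinate. Every $T>0$ of size $j$ is uniquely of the form
\[
T(S,x,t)=\begin{pmatrix}S&Sx\\{}^txS&S[x]+t\end{pmatrix},\qquad S>0,\quad x\in\QQ^{j-1},\quad t>0 .
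\]
Put $u_S=u/\det S$, so that $\det T/u=t/u_S$. Let $\omega_S$ be the Weil representation of $\Mp_2$ for the quadratic form $S[x]$.

\begin{lemma}\label{lem:FJ}
For each $S$ there is an $\Mp_2(\AA_f)$-equivariant map
\[
\beta_S:\Pi(U)\longrightarrow\bigl(\omega_S,\cS(\AA_f^{j-1})\bigr)\otimes\Pi(\langle u_S\rangle)
\]
such that $w_{T(S,x,t)}=(\mathrm{ev}_x\otimes w_t)\circ\beta_S$ for all $x$ and $t$.
\end{lemma}

\begin{proof}
We construct $\beta_S$ one prime at a time.

\medskip\noindent\textbf{Case 1: $q\in\Sigma$.}
If $U_q$ does not represent $S$, take $\beta_{S,q}=0$. Otherwise choose $x_S\in U_q^{j-1}$ with $Q(x_S)=S$, and $v\perp x_S$ with $\det(x_S,v)=1$. Then $Q(v)=u_S$. Put
\[
(\beta_{S,q}\varphi)(x,y)=\int_{\SO(U_q)}\varphi\bigl(h(x_S,\ x_Sx+yv)\bigr)\,dh .
\]
The map $h\mapsto hx_S$ is a closed embedding, so $h$ ranges over a compact set and the result is a Schwartz function. The group $\Mp_2$ acts on the last vector through $\omega_U=\omega_S\otimes\omega_{\langle u_S\rangle}$, so $\beta_{S,q}$ is equivariant. The tuple $(x_S,x_Sx+yv)$ has matrix $T(S,x,u_Sy^2)$ and determinant $y$. The two solutions of $u_Sy^2=t$ correspond to the two cosets of $\SO(U_q)$ in $\rO(U_q)$. This gives the identity.

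\medskip\noindent\textbf{Case 2: $q\notin\Sigma$.}
Write $\mathsf w=\mathsf w'\mathsf w''$ with $\mathsf w'\in\Sp_{2j-2}(\ZZ_q)$ and $\mathsf w''\in\SL_2(\ZZ_q)$. Consider the Heisenberg group $\mathcal H$ generated by
\[
\mathsf x(x)=m\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad
\mathsf y(y)=n\begin{pmatrix}0&y\\{}^ty&0\end{pmatrix},\qquad
\mathsf z(b)=n\begin{pmatrix}b&0\\0&0\end{pmatrix}.
\]
For $\Phi\in I_q(U,z)$ and $g\in\mathcal H\rtimes\Mp_2$, set
\[
\Psi(g)=\int_{\Sym_{j-1}(\QQ_q)}\Phi(\mathsf w'\,\mathsf z(b)\,g)\,\psi(-\tr Sb)\,db .
\]
This is a Jacquet integral in genus $j-1$, so it is defined for all $z$. On the left, $\Psi$ is invariant under the $\mathsf y(y)$ and transforms under $\mathsf z(b)$ by $\psi(\tr Sb)$. Under the Borel subgroup of $\Mp_2$ it transforms by
\[
\chi_U|\cdot|^{\frac j2+z}=\chi_S|\cdot|^{\frac{j-1}2}\cdot\chi_{\langle u_S\rangle}|\cdot|^{\frac12+z}.
\]
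Extend $\omega_S$ to $\mathcal H\rtimes\Mp_2$ by the Schr\"odinger representation, in which $\mathsf x(x)$ acts by translation. The smooth functions with the above equivariance form a representation isomorphic to $\omega_S\otimes I_q(\langle u_S\rangle,z)$. Under this isomorphism $\varphi\otimes\Phi'$ corresponds to
\[
hg\longmapsto\omega_S(hg)\varphi(0)\,\Phi'(g)\qquad(h\in\mathcal H,\ g\in\Mp_2).
\]
Up to a scalar, we let $\beta_{S,q}$ be $\Phi\mapsto\Psi$.

For $\operatorname{Re}z$ large, Fubini's theorem gives
\[
W_{T(S,0,t),q}(\Phi)=\int_{\QQ_q}\int_{\QQ_q^{j-1}}\Psi\bigl(\mathsf w''\,\mathsf y(y)\,n(s)\bigr)\psi(-ts)\,dy\,ds ,
\]
with $n(s)\in\SL_2$. If $\Psi$ corresponds to $\varphi\otimes\Phi'$, Fourier inversion in $y$ turns the right side into $C\varphi(0)W_{t,q}(\Phi')$, where $C\ne0$ does not depend on $t$. The resulting identity is polynomial in $q^{\pm z}$, so it holds at $z=z_q$. Translating $\Phi$ by $\mathsf x(x)$ gives it for $T(S,x,t)$, with $\varphi(x)$ in place of $\varphi(0)$.

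Since $\det T/u=t/u_S$, the normalizations of $w_{T,q}$ and $w_{t,q}$ differ by a constant independent of $x$ and $t$. We absorb this constant and $C$ into $\beta_{S,q}$. For almost all $q$, invariance under the integral points shows that $\beta_{S,q}(\Phi_q^0)$ is a multiple of $\mathbf 1_{\ZZ_q^{j-1}}\otimes\Phi_q^0$. Applying $\mathrm{ev}_0\otimes w_{1,q}$ shows that the multiple is $1$. So the tensor product of the local maps is defined.
\end{proof}

\subsection{The lift}

\begin{proof}[Proof of Theorem \ref{thm:lift}]
By Lemma \ref{lem:seed}, $\Pi(\langle u\rangle)$ maps onto $\tau_f$, and hence to the cusp forms of weight $\kappa+\frac12$. For $q\in\Sigma$ this map factors through $\omega_q^-$, on which $w_{t,q}$ spans the space of $\psi(t\,\cdot)$-Whittaker functionals. So the $t$-th Fourier coefficient is $c(t/u)\,w_t$ for some $c(t/u)\in\CC$. We put $c(t/u)=0$ when $w_t=0$. Thus $c\ne0$, and $c(y)\neq 0$ only if $y$ is a square at every $q\in\Sigma$. Lemma \ref{lem:levi} for $r=1$ and \eqref{eq:law} give
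\begin{equation}\label{eq:c}
c(ya^2)=a^\kappa\,\eta(a)\,c(y)\qquad(y\in\QQ_{>0},\ a\in\QQ^\times).
\end{equation}

Let $u'=\delta u$ with $\delta\in\QQ_{>0}$. Conjugation by $\operatorname{diag}(\delta,1)$ lifts to $\Mp_2(\AA)$ and preserves $\SL_2(\QQ)$. It turns $\omega_{\langle u\rangle}$ into $\omega_{\langle u'\rangle}$, hence $\Pi(\langle u\rangle)$ into $\Pi(\langle u'\rangle)$. It carries $w_t$ to $w_{\delta t}$, up to a constant independent of $t$. Therefore, for every $u'$, the series
\begin{equation}\label{eq:h}
h(Z_2;\Phi')=\sum_{t>0}c(t/u')\,w_t(\Phi')\,\bfe(tZ_2),\qquad\Phi'\in\Pi(\langle u'\rangle),
\end{equation}
converges and satisfies \eqref{eq:law} in genus one and weight $\kappa+\frac12$. This proves the theorem for $j=1$.

For $j\ge2$ take $\Pi=\Pi(U)$ and $k=\frac j2+\kappa$, and define the formal series
\[
F(Z;\Phi)=\sum_{T>0}c(\det T/u)\,w_T(\Phi)\,\bfe(\tr TZ).
\]
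By Lemma \ref{lem:levi} and \eqref{eq:c}, it satisfies \eqref{eq:law} term by term for $\gamma\in P(\QQ)$. Write $Z=\left(\begin{smallmatrix}Z_1&\zeta\\{}^t\zeta&Z_2\end{smallmatrix}\right)$ with $Z_1$ of size $j-1$, and $\beta_S\Phi=\sum_l\varphi_l\otimes\Phi'_l$. By Lemma \ref{lem:FJ}, the coefficient of $\bfe(\tr SZ_1)$ in $F$ is the finite sum
\[
\sum_l\Bigl(\sum_{x\in\QQ^{j-1}}\varphi_l(x)\,\bfe\bigl(S[x]Z_2+2\,{}^txS\zeta\bigr)\Bigr)\,h(Z_2;\Phi'_l).
\]
The first factor is a Jacobi theta series of weight $\frac{j-1}{2}$ for $\omega_S$, and the second is \eqref{eq:h} for $u'=u_S$. As $\beta_S$ is equivariant, each Fourier--Jacobi term of $F$ converges and satisfies \eqref{eq:law} for $\gamma\in\SL_2(\QQ)$.

Now let $\Phi$ range over the span of an $\Mp_{2j}(\ZZ)$-orbit. This is a finite-dimensional representation with finite image, and $F$ is a symmetric formal Fourier--Jacobi series of cogenus $j-1$ with values in its dual. Bruinier and Westerholt-Raum \cite{BR} proved that every symmetric formal Fourier--Jacobi series of genus $j\ge2$, cogenus between $1$ and $j-1$, weight in $\frac12\ZZ$ and type with finite image converges to a Siegel modular form. So $F$ converges and satisfies \eqref{eq:law} for $\Sp_{2j}(\ZZ)$. This group and $P(\QQ)$ generate $G(\QQ)$, and we obtain the required equivariant map.

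It remains to see that $F\neq0$. Choose $y$ with $c(y)\ne0$ and put $T=\operatorname{diag}(u_1,\dots,u_{j-1},yu_j)$. Then $U_q$ represents $T$ for all $q\in\Sigma$, so $w_T\neq0$, and $c(\det T/u)=c(y)\ne0$.
\end{proof}

\subsection{Failure of the basis problem in dimension $3j+2$}

\begin{corollary}\label{cor:orth}
Let $V_0$ be positive definite of dimension $3j+2$. If $j=2$, assume $V_0\not\cong E_8\otimes\QQ$. Then there is an irreducible cuspidal representation $\sigma$ of $\Mp_{2j}(\AA)$, generated by a cusp form of weight $\frac{3j+4}{2}$, with $\Theta_{V_0}(\sigma)=0$.
\end{corollary}

\begin{proof}
We first find a prime $p$ such that the class $[V_{0,p}]-[\mathbf D_p]$ contains a space of dimension $j$. Its anisotropic dimension is at most $4$ and has the parity of $j$, so any $p$ works if $j\ge3$.

If $j=2$, we need $V_{0,p}$ to be non-split. Such a $p$ exists, since otherwise $V_0\cong E_8\otimes\QQ$ by Hasse--Minkowski.

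If $j=1$, we need $V_{0,p}$ to have anisotropic dimension $3$. If there were no such $p$, then $V_0$ would be isomorphic at all finite primes to the rational space $H^{\oplus2}\oplus\langle t\rangle$ with the same determinant. Weil reciprocity would force the signatures to agree modulo $8$, but $5\not\equiv\pm1$.

By weak approximation, choose $U$ positive definite of dimension $j$ with $[U_p]=[V_{0,p}]-[\mathbf D_p]$. Let $\Phi\mapsto f_\Phi$ be the map of Theorem \ref{thm:lift} for $\kappa=j+2$. Suppose $\theta_{V_0}(f_\Phi,\varphi)(h)\neq0$ for some pure tensors $\Phi$ and $\varphi$. Varying their components at $p$ gives a non-zero $G(\QQ_p)$-invariant functional on $\omega_{V_{0,p}}\otimes\overline{\omega}_{U_p}$. But $V_{0,p}\oplus U_p(-1)$ has class $[\mathbf D_p]$ and dimension $4j+2$, which contradicts \ref{F:cons}. So the lift to $V_0$ vanishes on the representation generated by the $f_\Phi$, and any irreducible summand of it will do.
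\end{proof}

\section{Theta lifts and the cohomology of hyperbolic manifolds}\label{sec:coh}

From now on $V=V_0\oplus H$ has signature $(n,1)$, and $\mathfrak g=\mathfrak{so}(n,1)$.

\subsection{Cuspidal and interior classes}
We recall the following well-known fact.

\begin{lemma}\label{lem:interior}
For $j\le n/2$, the space $\rH^j_\cusp(M)$ maps isomorphically onto the image of $\rH^j_c(M,\CC)$ in $\rH^j(M,\CC)$, that is, onto the kernel of restriction to the cusps.
\end{lemma}

\begin{proof}
Harmonic cusp forms inject into this image by \cite{Bo}. Conversely, a closed form with compact support is cohomologous to an $L^2$ harmonic form $\alpha$, which is closed and coclosed. In upper half-space coordinates at a cusp, the constant term of $\alpha$ is therefore
\[
\sum_{|I|=j}c_I\,dx_I+\sum_{|I'|=j-1}c'_{I'}\,y^{n-2j}\,dy\wedge dx_{I'} .
\]
Square integrability gives $c'_{I'}=0$. The first sum represents the restriction of $[\alpha]$ to a torus covering the cusp, so it vanishes too.
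\end{proof}

\subsection{The archimedean correspondence}
The next lemma is a special case of the known description of the correspondence for cohomological representations (cf.\ \cite{Li,BMM}). We include a proof, since we must account for all extensions to $\rO(n,1)$.

\begin{lemma}\label{lem:arch}
Let $1\le j<\frac{n-1}{2}$ and $k=\frac{n+1}{2}$. Let $\sigma$ and $\pi$ be irreducible unitary representations of $\Mp_{2j}(\RR)$ and $\rO(n,1)$ such that $\sigma\otimes\pi$ is a quotient of $\omega_V$. Then $\rH^j(\mathfrak g,\SO(n);\pi)\ne0$ if and only if $\sigma$ is the holomorphic representation with lowest $\widetilde{\mathrm U}(j)$-type $\det^k$.
\end{lemma}

\begin{proof}
By \cite{Pr}, $\pi$ has the infinitesimal character of the trivial representation if and only if $\sigma$ has infinitesimal character $(k-1,\dots,k-j)$. The latter is that of the holomorphic representation.

By \cite{Ho}, a type of $\sigma$ or $\pi$ whose degree in the Fock model is minimal occurs in the joint harmonics, and the matching type occurs in the other representation. We use the following part of the description of the harmonics \cite{KV}. The types of $\rO(n)\times\rO(1)$ in the Fock model are the $[\lambda]\boxtimes\mathrm{sgn}^b$, where $\lambda$ is a partition with at most $j$ rows and $b\in\{0,1\}$. Such a type has degree $|\lambda|+b$. It is harmonic only if $\lambda$ has at most $j-b$ rows. The type $\bigwedge^j\CC^n\boxtimes1$ matches $\det^k$.

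Suppose $\sigma$ is the holomorphic representation. Its type of minimal degree is $\det^k$, so $\pi$ contains $\bigwedge^j\CC^n$. As $\pi$ is unitary with trivial infinitesimal character, it has cohomology in degree $j$.

Conversely, suppose $\pi$ has cohomology in degree $j$. By \cite[Ch.~VI]{BW}, its $\SO(n)$-types are $[(l,1^{j-1})]$ for $l\ge1$. Let $\mathrm{sgn}^b$ be the action of $\rO(1)$ on the type with $l=1$. This type has degree $j+b\le j+1$, and all the others have degree at least $j+1$. So it is harmonic, which forces $b=0$. Hence $\sigma$ contains a vector $v$ of type $\det^k$. The Casimir eigenvalue of $\sigma$ differs from that of the holomorphic representation by a non-zero multiple of $\sum\|X v\|^2/\|v\|^2$, where $X$ runs over an orthonormal basis of lowering operators. The two eigenvalues agree, so $v$ is a lowest weight vector.
\end{proof}

\subsection{Surjectivity and restriction}
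We use two further results.

\begin{theorem}[{Bergeron--Millson--M{\oe}glin \cite[\S\S4--7]{BMM}}]\label{thm:BMM}
Let $1\le j<n/3$. Let $\pi$ be an irreducible cuspidal representation of $\SO(V)(\AA)$ with $\rH^j(\mathfrak g,\SO(n);\pi_\infty)\neq0$. Then, after twisting by an automorphic character, $\pi$ has a cuspidal extension to $\rO(V)(\AA)$ equal to $\Theta_V(\sigma)$ for an irreducible cuspidal representation $\sigma$ of $\Mp_{2j}(\AA)$.
\end{theorem}

The next theorem extends to non-compact manifolds the Lefschetz property of Bergeron--Clozel \cite{BC}.

\begin{theorem}[Nair--Rai \cite{NR}]\label{thm:NR}
Let $V\subset V^+$ be isotropic spaces of signatures $(n,1)$ and $(n^+,1)$, with $2\le n<n^+$, and let $j\le n/2$. Let $M^+$ be a congruence manifold attached to $V^+$ and $0\ne\alpha\in\rH^j(M^+,\CC)$. Then there are $g\in\SO(V^+)(\QQ)$ and a congruence manifold $M$ attached to $V$ such that $x\mapsto gx$ induces a map $\iota:M\to M^+$ with $\iota^*\alpha\ne0$.
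\end{theorem}

\section{The range of cuspidal cohomology}\label{sec:proof}

\subsection{Vanishing}

\begin{proof}[Proof of Theorem \ref{thm:general}(i)]
Suppose $\rH^j_\cusp(M)\ne0$. The manifold $M$ is a connected component of an adelic quotient of $\SO(V)$. So there is an irreducible cuspidal representation $\pi$ of $\SO(V)(\AA)$ with $\rH^j(\mathfrak g,\SO(n);\pi_\infty)\ne0$.

In both cases of (i) we have $j<n/3$, and Theorem \ref{thm:BMM} provides $\sigma$ such that $\Theta_V(\sigma)$ is cuspidal. Characters are trivial on $\SO_0(n,1)$, so $\Theta_V(\sigma)$ still has cohomology in degree $j$. By Lemma \ref{lem:arch}, $\sigma$ contains a non-zero cusp form of weight $\frac{n+1}{2}=\frac{\dim V_0}{2}+1$. By \ref{F:tower}, $\Theta_{V_0}(\sigma)=0$.

If $n>3j+3$, then $\dim V_0\ge3j+3$, and this contradicts Theorem \ref{thm:basis}. In the exceptional case $V\cong(E_8\otimes\QQ)\oplus H$, and it contradicts Proposition \ref{prop:E8}.
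\end{proof}

\subsection{Non-vanishing}

\begin{proof}[Proof of Theorem \ref{thm:general}(ii)]
\textbf{Case 1: $n=3j+3$.}
Here $\dim V_0=3j+2$, and Corollary \ref{cor:orth} applies because $(V,j)$ is not exceptional. It gives $\sigma$, generated by a cusp form of weight $\frac{n+1}{2}$, with $\Theta_{V_0}(\sigma)=0$. Since $\dim V=3j+4$, Theorem \ref{thm:basis} shows that $\Theta_V(\sigma)\ne0$. By \ref{F:tower} this space is cuspidal.

Let $\pi$ be an irreducible summand of $\Theta_V(\sigma)$. Then $\sigma_\infty\otimes\pi_\infty$ is a quotient of $\omega_V$, so $\rH^j(\mathfrak g,\SO(n);\pi_\infty)\ne0$ by Lemma \ref{lem:arch}. For $K$ small we obtain a non-zero harmonic cusp form of degree $j$ on
\[
\rO(V)(\QQ)\backslash\rO(V)(\AA)/\SO(n)K .
\]
The components of this quotient are congruence manifolds attached to $V$, and the form is non-zero on one of them.

\medskip\noindent\textbf{Case 2: $2j\le n<3j+3$.}
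Add a positive definite space to $V$ to obtain $V^+$ of signature $(3j+3,1)$. Its determinant can be any negative square class, so we may assume that $(V^+,j)$ is not exceptional. By Case 1 and Lemma \ref{lem:interior}, some congruence manifold $M^+$ attached to $V^+$ has a non-zero class $\alpha\in\rH^j(M^+,\CC)$ with a compactly supported representative.

Choose $\iota:M\to M^+$ as in Theorem \ref{thm:NR}. This map comes from an inclusion of reductive $\QQ$-groups, so it is proper. Hence the non-zero class $\iota^*\alpha$ also has a compactly supported representative. By Lemma \ref{lem:interior}, $\rH^j_\cusp(M)\neq0$.
\end{proof}

\subsection*{Proof of Corollary \ref{cor:top}}
By Theorem \ref{thm:general}(i) and Lemma \ref{lem:interior}, the restriction of $\rH^j(M,\CC)$ to the cusps is injective. Dually, the cusps span $\rH_j(M,\QQ)$. Each cusp retracts to a closed flat manifold finitely covered by an $(n-1)$-torus, so its $j$-th Betti number is at most $\binom{n-1}{j}$. This proves (a).

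For (b), take $j=1$. The unipotent elements of a cusp group form a subgroup of finite index, so by (a) they generate a subgroup of finite index in $\rH_1(M,\ZZ)$. Finally, the class dual to a closed two-sided hypersurface has a compactly supported representative, so it is zero in $\rH^1(M,\CC)$. If the hypersurface were connected and non-separating, some loop would cross it exactly once, which is impossible. \qed

\end{document}
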